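\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\SP}{\#\mathrm{P}}

\title{Zeros, Anti-Gadgets, and a Dichotomy\\ for Approximating Tensor Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a dichotomy theorem for approximating the Holant value
\[
Z(G)=\sum_{x:E(G)\to\{0,\dots,d-1\}}\ \prod_{v}f_v(x|_{E(v)})
\]
on graphs of bounded degree. The domain size $d\ge2$ is arbitrary. The signatures $f_v$ are drawn from any open set $\Omega$ of complex tensors that has a member of arity at least three.

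The dividing line is the presence of zeros. In the first case, sufficiently large connected instances over any compact subset of $\Omega$ never vanish, and every such subset has a deterministic fully polynomial-time approximation scheme. In the second case, gadgets over $\Omega$ realize every nonzero tensor of even arity exactly, up to a scalar. In particular every invertible gadget has an anti-gadget, and approximating $|Z(G)|$ is $\SP$-hard for a finite subset of $\Omega$. As a consequence, we classify the finite signature sets in a family that is open and dense for the Hausdorff metric.

Barvinok's interpolation method needs a zero-free path from the given weights to a trivial instance. We assume only that there are no zeros near the given weights, and we construct the path. The main tool is a Decay Lemma, which derives exponential decay of correlations from local zero-freeness with no positivity assumption.
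\end{abstract}

\section{Introduction}

A partition function is a polynomial in the weights of a model, and the zeros of this polynomial have become a principal guide to the complexity of approximating it. If the weights can be joined to a trivial choice of weights through a region without zeros, then Barvinok's interpolation method gives an algorithm~\cite{Bar16,PR17}. For the hard-core and Ising models, zeros have also been turned into hardness proofs~\cite{dBBGPR24,GGH22}. This leaves two general questions. \emph{Is the absence of zeros near the given weights enough for an algorithm, when no path is known? And do zeros always bring hardness?}

For a single choice of weights the second answer is no. The number of solutions of a linear system over a finite field is often zero, and it is easy to compute. The questions therefore concern weights that may be perturbed. In this paper we answer both in the affirmative for Holant problems, also known as tensor networks, when each signature may be perturbed independently.

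Let $\Omega$ be an open set of complex signatures of bounded arity on a finite domain, with a member of arity at least three. It need not be connected, and it need not contain a nonnegative signature or a tractable one. We show that exactly one of two things happens.
\begin{itemize}
\item Over each compact subset of $\Omega$, all sufficiently large connected instances have nonzero value. Then each such subset has a fully polynomial-time approximation scheme (FPTAS).
\item There are arbitrarily large connected instances of value zero over a finite subset of $\Omega$. Then $\Omega$ can build every nonzero tensor of even arity, and approximation is $\SP$-hard for a finite subset of $\Omega$.
\end{itemize}
This has a consequence for ordinary Holant problems, which are given by a finite set $F$ of algebraic signatures. Either $F$ has an FPTAS, or it becomes $\SP$-hard to approximate once we add finitely many arbitrarily small perturbations of its members.

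The main new ingredient is on the algorithmic side. We cut the edges of an instance at random and follow the influence of a distant part of the instance on one edge. When most edges are cut, this influence is exponentially small. Local zero-freeness gives a differential inequality that carries the smallness back to the uncut instance. We can then restore the edges continuously, one sparse class at a time, without meeting a zero.

On the hardness side, we amplify a single cancellation until the semigroup of invertible gadgets becomes the whole general linear group. Every invertible gadget then has an \emph{anti-gadget} in the sense of Cai, Kowalczyk and Williams~\cite{CKW12}, that is, a gadget whose matrix is a multiple of its inverse.

For exact evaluation, the complex Holant dichotomy was proved recently, by Liu, Meng and Wang on the Boolean domain~\cite{LMW26} and by Zhou on every finite domain~\cite{Zho26}. We know of no earlier classification of approximation for general complex tensors. Section~\ref{sec:previous} compares our theorem with the known partial results and states what it leaves open.

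\section{Notation and Background}

Fix $d\ge2$ and $\Delta\ge3$. Let $V=\C^d$, with standard basis $e_0,\dots,e_{d-1}$. A \emph{signature} of arity $k$ is a tensor in $V^{\otimes k}$, not necessarily symmetric. A \emph{language} $\Omega$ is a set of signatures of arities between $1$ and $\Delta$, and $\Omega_k$ is its part of arity $k$. We call $\Omega$ an \emph{open language} if every $\Omega_k$ is open and $\Omega_r\ne\emptyset$ for some $r\ge3$. Topological terms refer to the Euclidean topology unless we say otherwise.

An \emph{$\Omega$-grid} $G$ is a finite multigraph, with loops allowed, in which each vertex has an ordering of its edge ends and a label from $\Omega$ of the matching arity. Its \emph{size} is its number of vertices. Its \emph{value} $Z(G)$ is the sum in the abstract, so each edge contracts two inputs by the bilinear form $u^\T v$. The value is the product of the values of the components.

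An \emph{$\Omega$-gadget} may also have an ordered list of $k$ dangling edges, and it then defines a tensor in $V^{\otimes k}$. A gadget may contain bare wires. A closed wire contributes the factor $d$ and can be discarded. We write $\cR_k$ for the set of all $\lambda T$, where $\lambda\in\C\setminus\{0\}$ and $T$ is the tensor of an $\Omega$-gadget with $k$ dangling edges. Members of $\cR_{2k}$ are also viewed as matrices on $V^{\otimes k}$. They are closed under products and transposes.

A language $K$ \emph{has an FPTAS} if the following holds for each fixed number field in $\C$. Given a $K$-grid with entries in that field and a rational $\varepsilon>0$, a deterministic algorithm finds $\widehat Z$ with $|\widehat Z-Z(G)|\le\varepsilon|Z(G)|$, in time polynomial in the input length and $1/\varepsilon$. A finite language with algebraic entries is \emph{hard} if, for each fixed $\alpha\in[0,1)$, approximating $|Z(G)|$ within a factor $2^{n^\alpha}$ on grids of size $n$ is $\SP$-hard under Turing reductions.

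We use the contraction lemma of Asano~\cite{Asa70} in the following form.

\begin{lemma}\label{lem:asano}
If $\alpha+\beta s+\gamma t+\kappa st\ne0$ whenever $|s|,|t|\le\delta$, then $|\kappa|\delta^2<|\alpha|$.
\end{lemma}
\begin{proof}
We have $\alpha\ne0$, so assume $\kappa\ne0$. Both roots of $\kappa s^2+(\beta+\gamma)s+\alpha$ have modulus greater than $\delta$, and their product is $\alpha/\kappa$.
\end{proof}

\section{From Zeros to Anti-Gadgets}\label{sec:gadgets}

Throughout this section $\Omega$ is an open language. We begin with what can be built without any zeros.

\begin{lemma}\label{lem:interior}
For every even $k\ge2$, the set $\cR_k$ has nonempty interior.
\end{lemma}
\begin{proof}
Every $T\in V^{\otimes k}$ is the tensor of a gadget with unrestricted labels of arity at most three. Indeed, copy the input $x$ with ternary equalities. For each possible input $a$, compute the bit $[x=a]$ by a circuit with gates of fan-in at most two. Apply to this bit the unary weight that is $T(a)$ at $1$ and is $1$ at $0$.

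Choose $r\ge3$ with $\Omega_r\neq\emptyset$. Pad every label to arity $r$ with tensor factors $e_0$. If necessary, add a vertex labeled $e_0^{\otimes r}$ to make the number of vertices even. Since $k$ is even, the number of padding inputs is even, and we join them in pairs. The tensor of the gadget is still $T$.

There are countably many unlabeled $r$-regular gadgets. Each gives a polynomial map $(V^{\otimes r})^n\to V^{\otimes k}$, and the images of these maps cover $V^{\otimes k}$. By Sard's theorem, one of the maps has a surjective differential at some point. Such points form a Zariski open set, so one of them lies in $\Omega_r^n$. The image of $\Omega_r^n$ then has an interior point.
\end{proof}

Next we obtain unary signatures as limits, even if all arities in $\Omega$ are even. At an invertible matrix, the map $M\mapsto MM^\T$ is a submersion onto the symmetric matrices. Hence $\cR_2$ contains a nonempty relatively open set of symmetric matrices. Choose a member of this set with distinct eigenvalues. It is diagonalized by a complex orthogonal matrix, so we may perturb its eigenvalues to have distinct nonzero moduli. After scaling we have an invertible symmetric $A\in\cR_2$ and a vector $w_0$ such that
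\[
Aw_0=w_0,\qquad w_0^\T w_0=1,\qquad A^n\longrightarrow w_0w_0^\T .
\]
Let $\cU$ be the set of invertible matrices in the interior of $\cR_2$, and put
\[
L=\{Mw_0: M\in\cU\}.
\]
This is a nonempty open subset of $V\setminus\{0\}$. We now allow additional vertices of degree one with labels in $L$, which we call \emph{leaves}. Let $\cC_k$ be the closure of the set of scalar multiples of the tensors of $\Omega$-gadgets with leaves and $k$ dangling edges. These sets are closed under tensor products and contractions.

\begin{lemma}\label{lem:leaves}
For even $k\ge2$, the set $\cC_k$ is the closure of $\cR_k$.
\end{lemma}
\begin{proof}
A pair of leaves $Mw_0$, $M'w_0$ is the limit of the matrices $MA^nM'^\T\in\cR_2$. This handles gadgets with an even number of leaves. If a gadget has an odd number of leaves, then counting edge ends shows that $\Omega_j\ne\emptyset$ for some odd $j$. Take a nonzero $f\in\Omega_j$. Since $L$ spans $V$, attaching $j$ suitable leaves to $f$ gives a grid of nonzero value. Adding this grid as a new component makes the number of leaves even.
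\end{proof}

\begin{definition}
The language $\Omega$ is \emph{tame} if every connected $\Omega$-grid with at least one leaf has nonzero value.
\end{definition}

The proof of Theorem~\ref{thm:main} will show that tameness does not depend on the choice of $A$.

\begin{lemma}\label{lem:plane}
If $\Omega$ is not tame, then $\cC_1$ contains a two-dimensional subspace of $V$.
\end{lemma}
\begin{proof}
Take a connected grid of value zero that has a leaf, with as few non-leaf vertices as possible. Delete a leaf, with label $a$. What remains is a gadget with tensor $u\in\cC_1$, and $a^\T u=0$.

We first arrange that $u\ne0$. This is clear if the neighbor of the deleted leaf is a leaf. Otherwise the neighbor has a label $f\in\Omega_k$. View $f$ as a $d\times d^{k-1}$ matrix. Then $u=fS$, where $S$ is the tensor of the gadget obtained by also deleting that neighbor. Up to the order of its inputs, $S$ is a tensor product of wires and of connected gadgets, each with a dangling edge. None of the factors is zero, since attaching leaves to a zero factor would contradict minimality. Thus $S\ne0$, and the linear map $f\mapsto fS$ is onto $V$. If $u=0$, a small change of $f$ within $\Omega_k$ therefore gives a nonzero $u$ with $a^\T u=0$.

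Write $a=M_0w_0$ with $M_0\in\cU$, and put $z=M_0^\T u$. The vectors $M^\T u$ with $M\in\cU$ form an open subset of $\cC_1$. So $z$ is a nonzero interior point of $\cC_1$, and $w_0^\T z=0$. In particular $A^nz\to0$.

Let $z_n=A^nz/\|A^nz\|$. For fixed $c\in\C$ and large $n$, the vector $z+c\|A^nz\|w_0$ lies in $\cC_1$. Applying $A^n$ and rescaling gives $z_n+cw_0\in\cC_1$. Let $z_\infty$ be a limit point of the unit vectors $z_n$. Then $w_0^\T z_\infty=0$, so $z_\infty$ and $w_0$ are linearly independent. The closed cone $\cC_1$ contains $z_\infty+cw_0$ for all $c$, and hence contains their span.
\end{proof}

\begin{lemma}[Anti-Gadget Lemma]\label{lem:anti}
If $\Omega$ is not tame, then $\cR_{2j}\supseteq\mathrm{GL}(V^{\otimes j})$ for every $j\ge1$. Moreover, $\cR_k$ contains every nonzero tensor for every even $k\ge2$.
\end{lemma}
\begin{proof}
We first show that $\cR_k$ is dense for even $k$. Let $u,u'$ be a basis of the subspace in Lemma~\ref{lem:plane}, let $N=d^k$, and let $n=2N$. For $T\in V^{\otimes(k+n)}$, define a polynomial map $\Psi_T:\C^n\to V^{\otimes k}=\C^N$ by contracting the last $n$ inputs of $T$ with $u+t_1u',\dots,u+t_nu'$.

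Since $u$ and $u'$ are independent, every multi-affine map arises this way, including $t\mapsto(t_1,\dots,t_N)$. Hence surjectivity of the differential of $\Psi_T$ at $0$ is a nonempty Zariski open condition on $T$. By Lemma~\ref{lem:interior} it holds for some $T\in\cR_{k+n}$. This $\Psi_T$ is dominant, so by Chevalley's theorem its image contains a nonempty Zariski open set and is dense. The image lies in $\cC_k$. By Lemma~\ref{lem:leaves}, $\cR_k$ is dense.

Now let $g\in\mathrm{GL}(V^{\otimes j})$, and let $\mathcal O$ be the set of invertible interior points of $\cR_{2j}$. The nonempty open set $g\mathcal O^{-1}$ meets the dense set $\cR_{2j}$. Thus $g$ is a product of two members of $\cR_{2j}$. Finally, $\mathrm{GL}(V^{\otimes k})$ is transitive on nonzero tensors, and $\cR_k$ contains one such tensor when $k$ is even.
\end{proof}

\section{Decay and Interpolation Techniques}\label{sec:interp}

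This section concerns set functions. In the application, the ground set will be the edge set of a grid, and a subset will record the edges that have not been cut.

Let $U$ be a finite set and let $p:2^U\to\C$. Given a \emph{weight} $w_u=(w_u^0,w_u^1)\in\C^2$ for each $u\in U$, put
\[
p[w]=\sum_{\sigma\subseteq U}p(\sigma)\prod_{u\notin\sigma}w_u^0\prod_{u\in\sigma}w_u^1 .
\]
Let $0<\delta\le1/2$. A weight is \emph{pure} if it is a nonzero multiple of $(1,y)$ or $(y,1)$ with $|y|\le\delta$.

\begin{definition}
The function $p$ is \emph{$\delta$-stable} if $p[w]\ne0$ whenever all weights are pure. Equivalently, for every $\sigma\subseteq U$, the polynomial
\[
p_\sigma(y)=\sum_{\tau\subseteq U}p(\sigma\oplus\tau)\prod_{u\in\tau}y_u
\]
has no zero with $\|y\|_\infty\le\delta$. Here $\oplus$ is symmetric difference.
\end{definition}

Stability excludes zeros only near the corners of the cube. It is preserved when we fix some elements to be present or absent. We write $u$ for the singleton $\{u\}$ when convenient.

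\begin{lemma}\label{lem:stable}
Let $p$ and $p'$ be $\delta$-stable functions on $2^U$ and $2^{U'}$.
\begin{enumerate}
\item[(a)] Write $p_\sigma=X+y_uY$, where $X$ and $Y$ do not involve $y_u$. Then $\delta<|Y/X|<1/\delta$ for $\|y\|_\infty\le\delta$.
\item[(b)] The function $\sigma\mapsto p(\sigma\cap U)\,p'(\sigma\cap U')$ on subsets of $U\cup U'$ is $\delta^2$-stable.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), both $X+y_uY$ and $p_{\sigma\oplus u}=Y+y_uX$ are nonzero for $|y_u|\le\delta$. For (b), start with $p_{\sigma\cap U}(y)\,p'_{\sigma\cap U'}(y')$. For each $u\in U\cap U'$ in turn, write the current polynomial as $\alpha+\beta y_u+\gamma y'_u+\kappa y_uy'_u$ and replace it by $\alpha+\kappa z_u$. By Lemma~\ref{lem:asano} it stays nonzero for $|z_u|\le\delta^2$. The final polynomial is the one required.
\end{proof}

Let $H$ be a graph on $U$ with maximum degree at most $D$, where $D\ge2$. We call $p$ \emph{multiplicative} if $p(\emptyset)=1$ and $p(\sigma\cup\tau)=p(\sigma)p(\tau)$ whenever $\sigma$ and $\tau$ are disjoint and no edge of $H$ joins them.

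Fix $v\in U$, and let $B$ be the ball of radius $R\ge1$ about $v$ in $H$. An \emph{environment} $b$ assigns a weight, not necessarily pure, to each element outside $B$. Summing over these elements gives a function on subsets $\sigma$ of $B$:
\[
p^b(\sigma)=\sum_{\tau\subseteq U\setminus B}p(\sigma\cup\tau)\prod_{u\notin B\cup\tau}b_u^0\prod_{u\in\tau}b_u^1 .
\]
When $p^b$ is stable and $v\notin\sigma$, put $\mu^b(\sigma)=p^b(\sigma\cup v)/p^b(\sigma)$.

\begin{lemma}[Decay Lemma]\label{lem:decay}
There are $C_0,c_0>0$, depending only on $\delta$ and $D$, with the following property. If $p$ is multiplicative and both $p^b$ and $p^{b'}$ are $\delta$-stable, then
\[
\left|\frac{\mu^b(\sigma)}{\mu^{b'}(\sigma)}-1\right|\le C_0e^{-c_0R}\qquad\text{for all }\sigma\subseteq B\setminus v .
\]
\end{lemma}
\begin{proof}
Put $r=\delta^2$ and $\rho=r/(4D)$. On subsets of $B\setminus v$, define
\[
a(\sigma)=p^b(\sigma\cup v)\,p^{b'}(\sigma),\qquad c(\sigma)=p^b(\sigma)\,p^{b'}(\sigma\cup v).
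\]
Rename $v$ as $v'$ in $p^{b'}$ and apply Lemma~\ref{lem:stable}(b). This shows that $a$ and $c$ come from one $r$-stable function by fixing $v$ and $v'$ in opposite ways. So they are $r$-stable. Two uses of Lemma~\ref{lem:stable}(a) give $|a_\sigma(y)/c_\sigma(y)|\le r^{-2}$ for $\|y\|_\infty\le r$. Hence
\[
h_\sigma(y)=\frac{r^2}{2}\left(\frac{a_\sigma(y)}{c_\sigma(y)}-1\right)
\]
is holomorphic and bounded by $1$ on this polydisc. Let
\[
N(\sigma)=\max_{\|y\|_\infty\le\rho}|h_\sigma(y)|.
\]
The quantity to be bounded is $2r^{-2}|h_\sigma(0)|$, so it suffices to bound $N(\sigma)$. We use the function $\varphi(x)=x\log(e/x)$, with $\varphi(0)=0$. It is concave on $[0,1]$.

\smallskip
\emph{Step 1: the gradient.} We claim that
\begin{equation}\label{eq:grad}
\sum_u|\partial_uh_\sigma(y)|\le\frac e\rho\,\varphi(N(\sigma))\qquad\text{for }\|y\|_\infty\le\rho .
\end{equation}
Assume $N=N(\sigma)>0$, since otherwise $h_\sigma=0$. Put $\eta=1/\log(e/N)\le1$. Since $e\rho\le r$, Hadamard's three circles theorem on complex lines through $0$ gives $|h_\sigma|\le N^{1-\eta}\le eN$ on the polydisc of radius $\rho e^\eta$. Choose numbers $\theta_u$ of modulus one with $\theta_u\partial_uh_\sigma(y)\ge0$. Cauchy's estimate for $\zeta\mapsto h_\sigma(y+\zeta\theta)$ on $|\zeta|\le\rho\eta$ gives~\eqref{eq:grad}.

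\smallskip
\emph{Step 2: changing one element.} Write $a_\sigma=X'+y_uY'$ and $c_\sigma=X+y_uY$. Then $a_{\sigma\oplus u}=Y'+y_uX'$ and $c_{\sigma\oplus u}=Y+y_uX$. Cross-multiplying gives the identity
\[
h_{\sigma\oplus u}-h_\sigma=(1-y_u^2)\,\frac{X+y_uY}{Y+y_uX}\,\partial_uh_\sigma .
\]
For $\|y\|_\infty\le\rho$ we have $r<|Y/X|<1/r$ and $|y_u|\le r/2$. So the factor in front of $\partial_uh_\sigma$ has modulus at most $4/r$. With $C_1=4e/(r\rho)$ we obtain
\begin{equation}\label{eq:flip}
\sum_u|h_{\sigma\oplus u}(y)-h_\sigma(y)|\le C_1\varphi(N(\sigma))\qquad\text{for }\|y\|_\infty\le\rho .
\end{equation}

\smallskip
\emph{Step 3: random deletion.} Delete the elements of $\sigma$ at independent exponential times of rate one, and let $\sigma_t$ be the set left at time $t$. For fixed $y$,
\[
\frac{d}{dt}\,\Ex\,h_{\sigma_t}(y)=\Ex\sum_{u\in\sigma_t}\bigl(h_{\sigma_t\setminus u}(y)-h_{\sigma_t}(y)\bigr).
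\]
Integrate, apply~\eqref{eq:flip}, and maximize over $y$. This gives, for every starting set $\sigma$,
\[
N(\sigma)\le\Ex N(\sigma_t)+C_1\int_0^t\Ex\,\varphi(N(\sigma_x))\,dx .
\]
Now fix $\sigma$ with $N(\sigma)>0$, and let $n(t)=\Ex N(\sigma_t)$. This function is smooth, with values in $(0,1]$. Apply the last inequality with starting set $\sigma_s$ and take expectations. The Markov property and Jensen's inequality give
\[
n(s)\le n(t)+C_1\int_s^t\varphi(n(x))\,dx\qquad(s\le t).
\]
Thus $-n'\le C_1\varphi(n)$. In terms of $\ell=\log(e/n)$ this reads $\ell'\le C_1\ell$, so $\ell(0)\ge e^{-C_1T}\ell(T)$. We take $T=\log(4D)$ and conclude that
\begin{equation}\label{eq:back}
N(\sigma)\le e\cdot n(T)^{\vartheta},\qquad\vartheta=(4D)^{-C_1}.
\end{equation}

\smallskip
\emph{Step 4: the sparse end.} Let $\Gamma$ be the family of sets $\{v_1,\dots,v_R\}$ such that $v,v_1,\dots,v_R$ is a simple path in $H$. Then $|\Gamma|\le D^R$.

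Suppose $\tau\subseteq B\setminus v$ contains no member of $\Gamma$. The component $S$ of $v$ in $H[\tau\cup v]$ lies within distance $R-1$ of $v$, so it has no neighbor outside $B$. By multiplicativity,
\[
p^b(\tau\cup v)=p(S)\,p^b(\tau\setminus S),\qquad p^b(\tau)=p(S\setminus v)\,p^b(\tau\setminus S),
\]
and likewise for $b'$. Hence $a(\tau)=c(\tau)$.

It follows that, for any $\tau\subseteq B\setminus v$, every monomial of $a_\tau-c_\tau$ has degree at least $\min_{\pi\in\Gamma}|\pi\setminus\tau|$. So $h_\tau$ vanishes to this order at $0$, and vanishes identically if $\Gamma$ is empty. The Schwarz lemma gives
\[
N(\tau)\le\sum_{\pi\in\Gamma}(4D)^{-|\pi\setminus\tau|}.
\]
Elements belong to $\sigma_T$ independently, each with probability at most $1/(4D)$. Therefore
\[
n(T)\le D^R\Bigl(\frac1{4D}+\frac1{4D}\Bigr)^R=2^{-R}.
\]
Together with~\eqref{eq:back}, this proves the lemma.
\end{proof}

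The Decay Lemma asks nothing of an environment except that the function inside the ball be stable. This lets us use it in an induction that moves more and more weights away from the corners, with no loss in $\delta$.

Let $p$ be multiplicative and $\delta$-stable. Fix $R$ with $C_0e^{-c_0R}\le1/8$, and let $B_v$ be the ball of radius $R$ about $v$. By greedy coloring, partition $U$ into classes $U_1,\dots,U_q$ so that the balls about distinct elements of one class are disjoint. Here $q$ depends only on $\delta$ and $D$. Put $S_j=U_1\cup\dots\cup U_{j-1}$, and for $v\in U_j$ put
\[
\lambda_v=\frac{p\bigl((S_j\cap B_v)\cup v\bigr)}{p(S_j\cap B_v)} .
\]
By Lemma~\ref{lem:stable}(a), $\delta<|\lambda_v|<1/\delta$. For $s\in\C^U$, let $P(s)=p[w]$, where $w_v=(1-s_v,\ s_v/\lambda_v)$.

\begin{lemma}[Path Lemma]\label{lem:path}
Let $\eta=\delta^4/32$ and $1\le j\le q$. Suppose that $|s_v-1|\le\eta$ on $S_j$, that $|s_v|\le2$ on $U_j$, and that $|s_v|\le\eta$ elsewhere. Then $P(s)\ne0$.
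\end{lemma}
\begin{proof}
For $u\notin U_j$, the weight $w_u$ is a nonzero multiple of $(y_u,1)$ if $u\in S_j$, and of $(1,y_u)$ otherwise. In both cases $|y_u|\le2\eta/\delta=\delta^3/16$, so $w_u$ is pure.

We prove the following for all $J\subseteq U_j$, by induction on $|J|$:
\begin{quote}
$p[w']\ne0$ for every $w'$ that agrees with $w$ on $\bigcup_{v\in J}B_v$ and is pure elsewhere.
\end{quote}
The case $J=\emptyset$ is stability, and the case $J=U_j$ gives the lemma.

Take $v\in J$, and let $b$ be the restriction of $w'$ to $U\setminus B_v$. The balls are disjoint, so the statement for $J\setminus v$ shows that $p^b$ is $\delta$-stable. Let $b'$ be the environment with all weights $(1,0)$, and let $\sigma=S_j\cap B_v$. Then $p^{b'}$ is $\delta$-stable and $\mu^{b'}(\sigma)=\lambda_v$. The Decay Lemma gives $|\mu^b(\sigma)-\lambda_v|\le|\lambda_v|/8$.

Write $(p^b)_\sigma=X+y_vY$. On the polydisc of radius $\delta$, the function $Y/X$ is holomorphic and bounded by $1/\delta$. Its value at $0$ is $\mu^b(\sigma)$. Evaluate it at the point $(y_u)_{u\in B_v\setminus v}$ from the first paragraph. The Schwarz lemma gives
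\[
|Y/X-\mu^b(\sigma)|\le\frac2\delta\cdot\frac{\delta^3/16}{\delta}=\frac\delta8\le\frac{|\lambda_v|}8 .
\]
Thus $Y/(\lambda_vX)$ is within $1/4$ of $1$. Finally, $p[w']$ is a nonzero multiple of
\[
(1-s_v)X+\frac{s_v}{\lambda_v}Y=X\left(1+s_v\Bigl(\frac{Y}{\lambda_vX}-1\Bigr)\right),
\]
which is nonzero because $|s_v|\le2$.
\end{proof}

With a zero-free path in hand, we can apply the method of Barvinok~\cite{Bar16}, with the enumeration of connected sets due to Patel and Regts~\cite{PR17}.

\begin{theorem}\label{thm:interp}
Fix $\delta$ and $D$, and let $p$ be multiplicative and $\delta$-stable, with $|U|=m$. Suppose that $p$ takes values in a fixed number field and that $p(\sigma)$ can be computed in time $2^{O(|\sigma|)}$ times a polynomial in the input length. Then $p(U)$ can be approximated within relative error $\varepsilon$ in time polynomial in the input length and $1/\varepsilon$.
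\end{theorem}
\begin{proof}
Let $g_j(t)=\min(1,\max(0,qt-j+1))$ for $t\in[0,1]$. On $[(j-1)/q,j/q]$ we have $g_i=1$ for $i<j$ and $g_i=0$ for $i>j$. Let $\psi_j$ be a Bernstein polynomial within $\eta/2$ of $g_j$. It has rational coefficients, with $\psi_j(0)=0$ and $\psi_j(1)=1$. There is an open neighborhood $\mathcal N$ of $[0,1]$ in $\C$ on which the choice $s_v=\psi_j(t)$, for $v\in U_j$, always satisfies the hypothesis of the Path Lemma for some index.

By~\cite[Lemma 2.2.3]{Bar16}, there are $\beta>1$ and a real polynomial $\chi$ with $\chi(0)=0$ and $\chi(1)=1$ that maps the disc $|t|\le\beta$ into $\mathcal N$. A small perturbation makes its coefficients rational. All these choices depend only on $\delta$ and $D$.

Set $s_v=\psi_j(\chi(t))$ for $v\in U_j$, and let $Q(t)=P(s)$. The polynomial $Q$ has degree $O(m)$ and no zero with $|t|\le\beta$. Also,
\[
Q(0)=1,\qquad p(U)=Q(1)\prod_v\lambda_v .
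\]
Factoring $Q$ shows that the Taylor polynomial of $\log Q$ of degree $k$ has error $O(m\beta^{-k})$ at $t=1$. So it suffices to compute this Taylor polynomial for $k=O(\log(m/\varepsilon))$.

For $T\subseteq U$, let $P_T$ be $P$ with $s_v=0$ for $v\notin T$. As formal power series in $s$,
\[
\log P=\sum_{S\subseteq U}\Lambda_S,\qquad\Lambda_S=\sum_{T\subseteq S}(-1)^{|S\setminus T|}\log P_T .
\]
The series $\Lambda_S$ consists of the monomials of $\log P$ that involve exactly the variables in $S$. After the substitution it is therefore divisible by $t^{|S|}$. By multiplicativity, $\Lambda_S=0$ when $H[S]$ is disconnected.

There are $mD^{O(k)}$ connected sets of size at most $k$, and they can be listed in time polynomial in this bound. For each of them, $\Lambda_S$ modulo $t^{k+1}$ is computed with $2^{O(k)}$ arithmetic operations from the $\lambda_v$ and the values $p(\sigma)$ with $\sigma\subseteq S$. The coefficients are polynomials of degree $O(k)$ in these values and the $1/\lambda_v$, so their bit lengths are polynomial as well.
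\end{proof}

\section{Main Result}

\begin{theorem}\label{thm:main}
Every open language $\Omega$ satisfies exactly one of the following.
\begin{enumerate}
\item[(1)] For every compact $K\subseteq\Omega$, the connected $K$-grids of value zero have bounded size, and $K$ has an FPTAS.
\item[(2)] Some finite subset of $\Omega$ has arbitrarily large connected grids of value zero. Every nonzero tensor of even arity is, up to a nonzero scalar, the tensor of an $\Omega$-gadget. Some finite subset of $\Omega$ with entries in $\Q(i)$ is hard.
\end{enumerate}
\end{theorem}

To state the consequence for finite languages, let $\mathfrak F$ be the space of all finite languages with a member of arity at least three. We give it the Hausdorff metric, where signatures of different arities are at infinite distance. Let $F^\varepsilon$ be the open $\varepsilon$-neighborhood of $F$. Call $F$ \emph{robustly zero-free} if, for some $\varepsilon>0$, the connected $F^\varepsilon$-grids of value zero have bounded size.

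\begin{theorem}\label{thm:generic}
The robustly zero-free languages form an open subset of $\mathfrak F$, and each of them with algebraic entries has an FPTAS. The complement of this subset is the closure of an open set in which every language with algebraic entries is hard.
\end{theorem}

The two cases of Theorem~\ref{thm:main} exclude each other by their statements about zeros. We show here that a tame language satisfies~(1). Section~\ref{sec:hard} shows that every other open language satisfies~(2), and then proves Theorem~\ref{thm:generic}.

\begin{proof}[Proof of tractability]
Let $\Omega$ be tame and let $K\subseteq\Omega$ be compact. Choose $w\in L$ with entries in $\Q(i)$, and put $W=ww^\T$. We will place matrices on the edges of a grid. An ordinary edge carries $I$. An edge that carries $W$ has been cut and closed off by two leaves.

\smallskip
\emph{Claim.} There is a rational $\gamma\in(0,1]$ with the following property. Let each edge $e$ of a connected $K$-grid carry $I+y_eW$ or $W+y_eI$, with $|y_e|\le\gamma$. If at least one edge is of the second kind, then the value is nonzero.

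\smallskip
To prove this, let $L$ contain the closed ball of radius $\varepsilon_0$ about $w$. Choose $\gamma\le\varepsilon_0^2/d$ so small that applying matrices $I+yW$ with $|y|\le\gamma$ to any inputs of a member of $K$ gives a member of $\Omega$. Absorb each matrix of the first kind into an endpoint of its edge. Replace each edge of the second kind by two leaves with arbitrary labels in the ball. Every component now has a leaf, so the value is nonzero.

We restore the edges of the second kind one at a time. With everything else fixed, the value is a bilinear form $\beta$ in the labels of the two leaves of the current edge. By induction it does not vanish when both labels are in the ball. Lemma~\ref{lem:asano}, applied to $\beta(w+se_i,w+te_i)$, gives $\varepsilon_0^2|\beta(e_i,e_i)|<|\beta(w,w)|$. Hence $\beta(w,w)+y_e\sum_i\beta(e_i,e_i)\ne0$. This is the value with $W+y_eI$ on the edge, and the claim follows.

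\smallskip
Put $\delta=\gamma/2$. Let $G$ be a connected $K$-grid with edge set $E$, and fix $e\in E$. For $\sigma\subseteq E$, let $Z_e(\sigma)$ be the value when
\begin{itemize}
\item the edges outside $\sigma$ carry $W$,
\item the edges of $\sigma\setminus e$ carry $I$, and
\item the edge $e$ carries $W+\delta I$ if $e\in\sigma$.
\end{itemize}
In the polynomial $(Z_e)_\sigma(y)$, each edge other than $e$ carries a matrix of one of the two kinds in the claim. The edge $e$ carries $(1+y_e)(W+y'I)$, where $y'$ is $\delta y_e/(1+y_e)$ or $\delta/(1+y_e)$. For $|y_e|\le\delta$ we have $|y'|\le\gamma$. So the claim shows that $Z_e$ is $\delta$-stable.

The function $p=Z_e/Z_e(\emptyset)$ is multiplicative on the line graph $H$ of $G$, which has maximum degree at most $D=2\Delta$. Each value $p(\sigma)$ is computed by summing over $d^{|\sigma|}$ assignments. Apply Theorem~\ref{thm:interp} to $p$ and to its restriction to $E\setminus e$. This approximates both terms on the right of
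\begin{equation}\label{eq:diff}
\delta\,Z(G)=Z_e(E)-Z_e(E\setminus e).
\end{equation}

It remains to show that these terms do not nearly cancel. Fix $R$ with $C_0e^{-c_0R}\le\delta^3/2$. If every edge is within distance $R$ of $e$ in $H$, then $G$ has bounded size, and we evaluate it exactly. Otherwise take an edge $e'$ at a greater distance, and put
\[
\mu=\frac{Z_e(E)}{Z_e(E\setminus e)},\qquad\mu'=\frac{Z_e(E\setminus e')}{Z_e(E\setminus\{e,e'\})}.
\]
These ratios come from two environments whose weights are $(0,1)$ or $(1,0)$. Since $|\mu'|<1/\delta$, the Decay Lemma gives $|\mu-\mu'|\le\delta^2/2$.

Let $Y$ be the value of $G$ with only $e'$ cut, and let $X$ be its value with both $e$ and $e'$ cut. Then $\mu'=1+\delta Y/X$. Apply the claim with $W$ on $e'$ and $I+yW$ on $e$. It gives $Y+yX\ne0$ for $|y|\le\gamma$, so $|Y/X|>\delta$. Therefore $|\mu'-1|>\delta^2$, and
\[
|\mu-1|\ge\delta^2/2 .
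\]
Since also $|\mu|<1/\delta$, equation~\eqref{eq:diff} shows that $Z(G)\neq0$ and that both terms on its right are $O(|Z(G)|)$. Approximating them within a small constant multiple of $\varepsilon$ approximates $Z(G)$ within $\varepsilon$.

For a disconnected grid of size $n$, treat each component with error $\varepsilon/(2n)$, where $\varepsilon\le1$, and multiply.
\end{proof}

\section{The Anti-Gadget Lemma in Action}\label{sec:hard}

The Anti-Gadget Lemma gives exact gadgets, but their labels need not be rational, and exactness is lost when the labels move. We need a condition for hardness that survives perturbation. We use contracting maps whose images cover a ball, as Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} do in one dimension~\cite{BGGS20}.

Consider five Boolean signatures, extended by zero to the whole domain: the ternary equality, the graph of \textsc{Nand}, and the unary signatures $(1,1)$, $(1,-1)$ and $(0,1)$. Let $\cT$ consist of the binary identity $I$ and the tensors $g\otimes g$ for these five $g$. All members of $\cT$ have even arity.

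For $T\in\cT$ of arity $k$, fix a rational basis of $V^{\otimes k}$ whose first vector is $T$. Identify $x\in\C^{d^k-1}$ with the line spanned by $(1,x)$. Then $T$ corresponds to $0$, and invertible matrices act on $x$ by fractional linear maps. Let $\mathbb B$ be the closed unit ball. Fix a finite set $\Xi\subseteq\mathbb B$ with coordinates in $\Q(i)$ such that the balls $\xi+\frac18\mathbb B$ cover $\mathbb B$.

For $\xi\in\Xi$, the map $x\mapsto\xi+x/2$ comes from an invertible matrix. Fix an open neighborhood $\mathcal O_{T,\xi}$ of this matrix in $\mathrm{GL}(V^{\otimes k})$, so small that the map $\phi$ of each member satisfies:
\begin{enumerate}
\item[(i)] $\phi$ maps $4\mathbb B$ into itself, with Lipschitz constant at most $2/3$;
\item[(ii)] $\phi^{-1}$ maps $\xi+\frac18\mathbb B$ into $\mathbb B$.
\end{enumerate}

\begin{definition}
A finite language is \emph{rich} if, for every $T\in\cT$, its gadgets realize up to scalars a member of each $\mathcal O_{T,\xi}$, and also a \emph{seed} tensor that corresponds to an interior point of $\mathbb B$.
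\end{definition}

Richness is witnessed by finitely many gadgets that satisfy open conditions. It is therefore an open condition in $\mathfrak F$, and it passes to supersets.

\begin{lemma}\label{lem:approx}
Let $F$ be rich, $T\in\cT$, and $x\in\mathbb B$. For every $m$, some $F$-gadget of size $O(m)$ corresponds to a point within $2(2/3)^m$ of $x$. If $F$ has algebraic entries and $x=0$, then the gadget and its tensor can be computed in time polynomial in $m$.
\end{lemma}
\begin{proof}
Let $\phi_\xi$ be the map of the gadget for $\mathcal O_{T,\xi}$, and put $x_0=x$. Given $x_{j-1}\in\mathbb B$, choose $\xi_j\in\Xi$ within $1/8$ of it, and set $x_j=\phi_{\xi_j}^{-1}(x_{j-1})$. By (ii), $x_j\in\mathbb B$. The composition $\phi_{\xi_1}\circ\dots\circ\phi_{\xi_m}$ sends $x_m$ to $x$. By (i), it sends the seed to a point within $2(2/3)^m$ of $x$. In homogeneous coordinates, the computation consists of $O(m)$ multiplications by fixed matrices, together with comparisons in a fixed number field.
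\end{proof}

The next proof recovers an exact count from approximations to differences, a device also used in~\cite{Kup15,GG17}.

\begin{lemma}\label{lem:hard}
Every rich language $F$ with algebraic entries is hard.
\end{lemma}
\begin{proof}
Let $C$ be a Boolean circuit with $m$ inputs and $a$ satisfying assignments. For an integer $0\le b\le2^m$, let $C_b(s,x)$ be $C(x)$ if $s=0$ and $[x<b]$ if $s=1$. Then
\[
a-b=\sum_{s,x}(-1)^sC_b(s,x).
\]
This is the value of a grid of polynomial size over the five Boolean signatures. Two copies of that grid, with corresponding vertices merged, form a $\cT$-grid of value $(a-b)^2$.

Replace its labels by the gadgets of Lemma~\ref{lem:approx}, with polynomially many bits of accuracy. The resulting $F$-grid has value $\lambda((a-b)^2+\theta)$, where $\lambda\ne0$ is known and $|\theta|\le1/100$. If this grid has size $n$, query the oracle on $N$ disjoint copies and take an $N$th root. The error factor is $2^{(Nn)^\alpha/N}$, which is below $1.01$ for some $N$ polynomial in $n$. So we can decide whether $a=b$, and otherwise estimate $|a-b|$ within a factor $1.1$.

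Start with $b=0$. Given an estimate $\widehat x$ of $a-b>0$, increase $b$ by $\lceil\widehat x/1.1\rceil$. This keeps $b\le a$ and at least halves $a-b$. After $O(m)$ rounds we have found $a$.
\end{proof}

\begin{proof}[Proof of hardness in Theorem~\ref{thm:main}]
Suppose $\Omega$ is not tame. The statement about tensors of even arity is the Anti-Gadget Lemma. It implies that $\Omega$ has a finite rich subset. After a small perturbation this subset has entries in $\Q(i)$, and it is hard by Lemma~\ref{lem:hard}.

For the zeros, realize the matrix $X$ of a cyclic permutation of the domain, up to a scalar. Discard the components of the gadget that have no dangling edge. What remains is connected, because $X$ has rank greater than one. It has a vertex, because $X$ is not scalar. A cycle of $n$ copies is a connected grid whose value is a multiple of $\operatorname{tr}X^n$. This is zero whenever $d$ does not divide $n$.
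\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Suppose $F$ is robustly zero-free with radius $\varepsilon$. Then so is every language within distance $\varepsilon/2$ of $F$, with radius $\varepsilon/2$. The open language $F^\varepsilon$ cannot satisfy case (2) of Theorem~\ref{thm:main}. So its compact subset $F$ has an FPTAS.

We show that the complement is the closure of the open set of rich languages. With Lemma~\ref{lem:hard}, this completes the proof. If $F$ is not robustly zero-free, then for every $\varepsilon>0$ the closure of $F^{\varepsilon/2}$ violates case (1) for $F^\varepsilon$. So $F^\varepsilon$ satisfies case (2) and contains a finite rich set $F'$. The language $F\cup F'$ is rich and lies within $\varepsilon$ of $F$.

Conversely, let $F$ be rich and take $\Omega=F^\varepsilon$ for any $\varepsilon>0$. By Lemma~\ref{lem:approx} with $T=I$, the closure of $\cR_2$ contains a neighborhood of $I$. Since $\mathrm{GL}(V)$ is connected, products from this neighborhood exhaust it, so $\cR_2$ is dense. The last paragraph of the proof of Lemma~\ref{lem:anti} gives $\cR_2\supseteq\mathrm{GL}(V)$. The cycles above then show that $F$ is not robustly zero-free.
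\end{proof}

\section{Zeros and Previous Work}\label{sec:previous}

Barvinok's method was applied to edge-coloring models and tensor networks by Regts~\cite{Reg18}, for tensors close to the all-ones tensor, and was made polynomial-time by Patel and Regts~\cite{PR17}. It requires a zero-free region that reaches a point where the partition function is trivial. The same assumption underlies the derivations of correlation decay from zero-freeness by Gamarnik~\cite{Gam23} and Regts~\cite{Reg23}. The Decay Lemma and the Path Lemma remove it. The path they produce depends on the instance and need not stay inside $\Omega$.

Local zero-freeness has been used before at nonnegative weights. On lattices it is one of the conditions of complete analyticity of Dobrushin and Shlosman~\cite{DS87}. On general graphs of bounded degree, Chen, Liu and Vigoda~\cite{CLV21}, following Alimohammadi, Anari, Shiragur and Vuong~\cite{AASV21}, deduce spectral independence from it and obtain randomized algorithms. Step~1 of the Decay Lemma is related to their use of analyticity to bound total influence. Their algorithms sample from a Gibbs distribution, which is not available at complex weights.

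For the hard-core model, de Boer, Buys, Guerini, Peters and Regts~\cite{dBBGPR24} proved, building on~\cite{BGGS20}, that every zero is a limit of $\SP$-hard parameters. Galanis, Goldberg and Herrera-Poyatos~\cite{GGH22} derived hardness from zeros for the Ising model. These arguments use rational maps of one variable that are specific to the model. Lemmas~\ref{lem:plane} and~\ref{lem:anti} work in every dimension. The estimate following~\eqref{eq:diff} also shows that a large vanishing grid need not have a spare edge at which to attach a gadget.

Our results allow the signatures to be perturbed independently and in all directions. Accordingly, the hard languages in Theorem~\ref{thm:generic} may contain several signatures near each member of $F$. We do not classify the nowhere dense set of finite languages that lies between the two open sets. We also leave open the corresponding question when the number of signatures is prescribed, so that all copies of a signature must be perturbed in the same way.

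\end{document}
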